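\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\def\eps{\varepsilon}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\Aff{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\bA{\mathbf{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cU{\mathcal{U}}
\def\cZ{\mathcal{Z}}
\def\Mat{\mathrm{Mat}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{On generic pairs of commuting integer matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
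\subjclass[2020]{11D45 (primary); 14G05, 15A27, 15B36 (secondary)}
\keywords{Commuting matrices, Batyrev--Manin exponent, orbital integrals}

\begin{document}

\begin{abstract}
The number of commuting pairs of $d\times d$ matrices with entries in $[-N,N]\cap\Z$ has order $N^{d^2+1}$, but almost all of these pairs lie on a proper subvariety of the commuting variety. We prove that once a suitable proper subvariety is removed, the number of pairs which remain is
\[ N^{d^2/4+O(d^{3/2})}, \]
and that removing a further thin set does not change this estimate. This determines the Batyrev--Manin growth exponent of the commuting variety to leading order. The main ingredient is a bound for the number of commuting integer matrices with a given simple joint spectrum, which is uniform in the spectrum. For generic spectra it has the optimal exponent $\lfloor d^2/4\rfloor$, for every $d\geq2$. The uniformity comes from the Ohsawa--Takegoshi extension theorem.
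\end{abstract}
\maketitle

\section{Introduction}

Pairs of commuting $d\times d$ matrices have long been studied in algebra and geometry. By work of Motzkin--Taussky \cite{MT1955}, they form a geometrically irreducible variety $\cC_d$, of dimension $d^2+d$, and Feit--Fine \cite{FF1960} counted its points over every finite field. Interest in its integral points is more recent. Let $\Mat_d(\Z,N)$ be the set of $d\times d$ matrices with entries in $[-N,N]\cap\Z$. For any set $\Theta$ of pairs of matrices, we put
\[ \mathfrak{C}_d(N;\Theta)=|\{(A,B)\in\Mat_d(\Z,N)^2\setminus\Theta : AB=BA\}|, \]
and we abbreviate $\mathfrak{C}_d(N;\emptyset)$ to $\mathfrak{C}_d(N)$.

Browning--Sawin--Wang \cite{BSW2024} showed that $\mathfrak{C}_d(N)\ll_d N^{d^2+2-2/(d+1)}$, and predicted that the true exponent is $d^2+1$. Chapman--Mudgal \cite{CM2025} proved this for $d=3$ and found an asymptotic formula for $d=2$. The general case was recently settled by Luo--Song--Zeng \cite{LSZ2026}, who obtained
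\begin{equation}\label{eqn1.1}
\mathfrak{C}_d(N)=c_dN^{d^2+1}+O_d(N^{d^2+1-1/(d+1)})
\end{equation}
with an explicit constant $c_d>0$.

The whole of the main term in \eqref{eqn1.1} comes from the trivial solutions, for which $I,A,B$ are linearly dependent. When $d\geq3$ these lie on a proper subvariety of $\cC_d$. There are other large special families. For instance, the pairs $(A,A^2)$ and $(A,A^3)$ contribute $\gg_d N^{d^2/2}$ and $\gg_d N^{d^2/3}$ solutions respectively. From the point of view of Batyrev--Manin \cite{BM1990}, the basic arithmetic invariant of $\cC_d$ is the exponent which remains after all accumulating subvarieties have been discarded. As far as we know, the error term in \eqref{eqn1.1} is the best upper bound for it in the literature.

Our first result determines this exponent to leading order. Modern forms of Manin's conjecture allow the removal of a \emph{thin set}, and we cover these too. Recall that a subset of $\cC_d(\Q)$ is thin if it lies in a finite union of sets of two types. The first type is the set of rational points of a proper closed subvariety. The second is the image of the rational points of a geometrically irreducible variety under a dominant, generically finite morphism of degree at least $2$.

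\begin{theorem}\label{thm1.1}
For every $d\geq2$, there is a proper closed subvariety $\cZ$ of $\cC_d$, defined over $\Q$, such that
\begin{equation}\label{eqn1.2}
\mathfrak{C}_d(N;\cZ)\ll_d N^{d^2/4+6d^{3/2}}.
\end{equation}
On the other hand, for every thin set $\Theta\subset\cC_d(\Q)$ and all sufficiently large $N$, we have
\begin{equation}\label{eqn1.3}
\mathfrak{C}_d(N;\Theta)\gg_{d,\Theta} N^{\lfloor d^2/4\rfloor+3}/\log N.
\end{equation}
\end{theorem}

Thus, for large $d$, the number of generic commuting pairs is roughly the fourth root of the total. The bound \eqref{eqn1.2} is stronger than the error term in \eqref{eqn1.1} for all $d\geq64$. It saves $(3/4-o(1))d^2$ in the exponent, where \eqref{eqn1.1} saves less than $1$.

We prove Theorem \ref{thm1.1} by sorting the pairs according to their eigenvalues. A commuting tuple $\bA=(A_1,\dots,A_k)$ of complex $d\times d$ matrices can be simultaneously triangularised, and its $i$th diagonal entries then form a point $x_i=(x_{i,1},\dots,x_{i,k})\in\CC^k$. We call $x=(x_1,\dots,x_d)\in\CC^{kd}$ the \emph{joint spectrum} of $\bA$. It is well defined up to the order of the $x_i$, and we say that it is \emph{simple} if they are distinct. A polynomial in $x$ is \emph{symmetric} if it is invariant under permutations of the $x_i$. Let $r_N(x)$ be the number of commuting tuples in $\Mat_d(\Z,N)^k$ with joint spectrum $x$. For generic spectra, we find the exact exponent in every dimension.

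\begin{theorem}\label{thm1.2}
Let $d\geq2$ and $k=2$. There is a non-zero symmetric polynomial $F\in\Z[x]$ such that, for every $\eps>0$, we have
\[ \max_{F(x)\neq0}r_N(x)\ll_{d,\eps}N^{\lfloor d^2/4\rfloor+\eps}. \]
For every non-zero symmetric $F\in\Z[x]$ and all sufficiently large $N$, this maximum is $\gg_{d,F}N^{\lfloor d^2/4\rfloor}$.
\end{theorem}

The upper bound here is a case of an estimate which holds for all simple spectra. Let $D(x)$ be the tuple of diagonal matrices with joint spectrum $x$, and let $\cU\cong\CC^{d(d-1)/2}$ be the group of complex upper triangular matrices with ones on the diagonal. We define
\[ J_\lambda(x)=\int_{\cU}\big(1+\|uD(x)u^{-1}\|^2\big)^{-\lambda}\,du\quad\text{and}\quad\nu(x)=\inf\{\lambda>0:J_\lambda(x)<\infty\}, \]
where $du$ is Lebesgue measure. Up to a constant factor, $J_\lambda(x)$ is an integral over the complex conjugacy class of $D(x)$; see \eqref{eqn3.1}. Hence $2\nu(x)$ is the exponent of volume growth of that class.

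\begin{theorem}\label{thm1.3}
Let $d\geq2$, $k\geq1$ and $\eps>0$. For every simple $x\in\CC^{kd}$ and every $N\in\N$, we have
\[ r_N(x)\ll_{d,k,\eps}N^{\nu(x)+\eps}. \]
\end{theorem}

For a fixed orbit, the comparison of integral points with volumes is the subject of well-known work of Duke--Rudnick--Sarnak \cite{DRS1993} and Eskin--Mozes--Shah \cite{EMS1996}. Their estimates depend on the orbit, whereas our spectra may be as large as $N$. The point of Theorem \ref{thm1.3} is that its implied constant does not depend on $x$. It plays the role that uniform bounds for restricted divisor correlations play in \cite{CM2025}.

When $k=1$ we have $\nu(x)=d(d-1)/2$, and Theorem \ref{thm1.3} is the bound conjectured by Habegger--Ostafe--Shparlinski \cite{HOS2022}, in the case of a squarefree characteristic polynomial. See \cite{BGS2026,Ha2026} for recent work on that conjecture. For one matrix, the relevant local volumes are the usual orbital integrals, which are controlled by the discriminant through a theorem of Harish-Chandra. Bounds uniform in the prime are discussed by Kottwitz and Cluckers--Gordon--Halupczok in the appendices to \cite{ST2016}. Our concern is with $k\geq2$, where the discriminant of one matrix gives about twice the correct exponent.

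We therefore construct substitutes for the discriminant. Starting from the convergence of $J_\lambda$ at a single point, we use the Ohsawa--Takegoshi theorem \cite{OT1987} to produce a polynomial of controlled degree which does not vanish there. This polynomial makes a certain algebraic differential form regular, and regularity bounds the orbital integrals over every completion of $\Q$ at once. The polynomial then cancels by the product formula.

Several ideas in this argument are borrowed. The passage from fibre integrals to holomorphic functions on the base, using a circle action, follows Berndtsson's complex form of Pr\'ekopa's theorem \cite{Be1998}. We remove a loss in the degree by Viehweg's fibre product trick \cite{Vi1983}. The use of regular forms on a resolution to control $p$-adic measures is in the spirit of Aizenbud--Avni \cite{AA2016}. Finally, we count spectra by means of mixed traces, as Ellenberg--Venkatesh \cite{EV2006} and Lemke Oliver--Thorne \cite{LT2022} do when counting number fields.

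\subsection*{Organisation} In \S\ref{sec2} we study the integrals $J_\lambda$ and bound the generic value of $\nu$. We transfer this information to real and $p$-adic orbital integrals in \S\ref{sec3}, and deduce Theorem \ref{thm1.3} in \S\ref{sec4}. Theorems \ref{thm1.1} and \ref{thm1.2} are proved in \S\ref{sec5}. In \S\ref{sec6} we treat longer tuples and describe what remains open.

\subsection*{Notation} Subscripts on $\ll$ and $O$ indicate the parameters on which the implied constants depend. From now on, all constants may depend on $d$ and $k$. We write $\kappa=\lfloor d^2/4\rfloor$ and
\[ \Delta(x)=\prod_{i\neq j}(x_{i,1}-x_{j,1}). \]
For a vector, a matrix or a tuple of matrices, $\|\cdot\|$ is the Euclidean norm of the list of entries. For a place $v$ of $\Q$, we extend the standard absolute value $|\cdot|_v$ to $\overline{\Q}_v$, and apply it to such lists by taking the maximum. We give $\R$ Lebesgue measure, and $\Q_p$ the Haar measure for which $\Z_p$ has mass $1$. Tuples of matrices are conjugated componentwise.

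\section{Volumes of complex conjugacy classes}\label{sec2}

Our goals in this section are to construct the polynomials described above, and to show that $\nu\leq\kappa$ generically. We start with a change of variables. Let $D_1=\diag(a_1,\dots,a_d)$, with the $a_i$ distinct. For $i<j$, the $(i,j)$ entry of $uD_1u^{-1}$ is $(a_j-a_i)u_{ij}$ plus a polynomial in entries of $u$ which are closer to the diagonal. Hence
\begin{equation}\label{eqn2.1}
u\longmapsto uD_1u^{-1}-D_1
\end{equation}
is a bijection from $\cU$ to the strictly upper triangular matrices, with constant Jacobian. In particular, $\nu(x)\leq d(d-1)/2$ whenever $\Delta(x)\neq0$.

We use the following form of the theorem of Ohsawa--Takegoshi \cite{OT1987}.

\begin{lemma}\label{lem2.1}
Let $\varphi$ be plurisubharmonic on $\CC\times\CC^n$, and let $f$ be an entire function on $\CC^n$ with $\int|f(w)|^2e^{-\varphi(0,w)}\,dw<\infty$. Then there is an entire function $h$ on $\CC\times\CC^n$ such that $h(0,w)=f(w)$ and
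\[ \int|h(z,w)|^2e^{-\varphi(z,w)}(1+|z|^2)^{-2}\,dz\,dw<\infty. \]
\end{lemma}

In the next lemma, it is important that the term $2kd$ does not grow with $s$.

\begin{lemma}\label{lem2.2}
Let $\lambda>0$ and $s\in\N$, and suppose that $J_\lambda(x^0)<\infty$. Then there is a homogeneous polynomial $P\in\CC[x]$, of degree at most $s\lambda+2kd$, such that $P(x^0)\neq0$ and
\begin{equation}\label{eqn2.2}
\int_{\CC^{kd}}|P(x)|^2J_\lambda(x)^s(1+\|x\|^2)^{-2kd}\,dx<\infty.
\end{equation}
\end{lemma}

\begin{proof}
The entries of $uD(x)u^{-1}$ are polynomials in $x$ and $u$. Thus
\[ \varphi(x,u_1,\dots,u_s)=\lambda\sum_{j=1}^s\log\big(1+\|u_jD(x)u_j^{-1}\|^2\big) \]
is plurisubharmonic on $\CC^{kd}\times\cU^s$. The integral of $e^{-\varphi}$ over $\{x^0\}\times\cU^s$ is $J_\lambda(x^0)^s$, which is finite. We extend the constant function $1$ from this subspace by applying Lemma \ref{lem2.1} once for each coordinate $z$ of $x-x^0$. After each step, we add the plurisubharmonic function $2\log(1+|z|^2)$ to the weight. We obtain an entire function $h$, equal to $1$ when $x=x^0$, such that
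\begin{equation}\label{eqn2.3}
\int_{\CC^{kd}\times\cU^s}|h|^2e^{-\varphi}(1+\|x\|^2)^{-2kd}<\infty.
\end{equation}

For $|\zeta|=1$, conjugate all the $u_j$ by $\diag(\zeta^{-1},\dots,\zeta^{-d})$. This matrix is unitary and commutes with $D(x)$, so both $\varphi$ and the measure are preserved. Every coordinate on $\cU^s$ is multiplied by a positive power of $\zeta$. The average of $h$ over this circle action is therefore $Q(x)=h(x,I,\dots,I)$. By \eqref{eqn2.3} and the Cauchy--Schwarz inequality, the entire function $Q$ satisfies \eqref{eqn2.2}. Moreover, $Q(x^0)=1$.

Restricting $u$ to a bounded set shows that $J_\lambda(x)\gg_\lambda(1+\|x\|^2)^{-\lambda}$. Hence the function $|Q(x)|^2(1+\|x\|^2)^{-s\lambda-2kd}$ is integrable. The mean value inequality on unit balls now shows that $|Q(x)|(1+\|x\|)^{-s\lambda-2kd}$ is bounded, so $Q$ is a polynomial of degree at most $s\lambda+2kd$. Its homogeneous part of degree $j$ is the average of $\zeta^{-j}Q(\zeta x)$ over $|\zeta|=1$. Since $J_\lambda(\zeta x)=J_\lambda(x)$, every homogeneous part satisfies \eqref{eqn2.2}. At least one of them is non-zero at $x^0$.
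\end{proof}

We next exhibit spectra for which $\nu$ is small. They lie on a hyperbola.

\begin{lemma}\label{lem2.3}
Let $k=2$ and $x_i=(a_i,a_i^{-1})$, where $a_1,\dots,a_d$ are distinct and non-zero. Then $\nu(x)\leq\kappa$.
\end{lemma}

\begin{proof}
For $w\in\cU$, let $m_j(w)$ be the Euclidean norm of the vector of $j\times j$ minors formed from the first $j$ rows of $w$. The convergence of the Gindikin--Karpelevich integral for $\SL_d(\CC)$ (see \cite[Chapter IV, \S6]{He1984}) gives
\begin{equation}\label{eqn2.4}
\int_{\cU}\prod_{j=1}^{d-1}m_j(w)^{-2\theta}\,dw<\infty\qquad\text{for every }\theta>1.
\end{equation}
We have $uD(x)u^{-1}=(A,A^{-1})$, where $A=uD_1u^{-1}$. By \eqref{eqn2.1}, we may take $w=D_1^{-1}A\in\cU$ as the variable of integration in $J_\lambda(x)$. Put $R=(1+\|A\|^2+\|A^{-1}\|^2)^{1/2}$, so that $\|w\|,\|w^{-1}\|\ll_xR$. Since $\det w=1$, Jacobi's identity shows that each $j\times j$ minor of $w$ is, up to sign, a $(d-j)\times(d-j)$ minor of $w^{-1}$. Hence
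\[ \prod_{j=1}^{d-1}m_j(w)\ll_x\prod_{j=1}^{d-1}R^{\min\{j,d-j\}}=R^\kappa. \]
Taking $\theta=\lambda/\kappa$ in \eqref{eqn2.4}, we see that $J_\lambda(x)<\infty$ for every $\lambda>\kappa$.
\end{proof}

\begin{prop}\label{prop2.4}
Let $k=2$. There is a non-zero symmetric $F\in\Z[x]$, divisible by $\Delta$, such that $\nu(x)\leq\kappa$ whenever $F(x)\neq0$.
\end{prop}

\begin{proof}
Let $\lambda>\kappa$. Applying Lemma \ref{lem2.2}, with $s=1$, at a point given by Lemma \ref{lem2.3}, we find that $J_\lambda$ is finite almost everywhere. Thus $\nu\leq\kappa$ almost everywhere. It now suffices to show that $\nu$ is constant on a non-empty Zariski open set defined over $\Q$. Indeed, we may then take a non-zero integer polynomial vanishing on the complement, and let $F$ be the product of $\Delta$ and all permutations of this polynomial.

Regard $\cU$ as an affine space over $\Q$. By Hironaka's theorem \cite{Hi1964}, there is a smooth variety $W$ over $\Q$, projective over $\Aff^{2d}$, with two properties. It contains $\Aff^{2d}\times\cU$ as the complement of a simple normal crossings divisor $\sum E_i$, and the map $(x,u)\mapsto[1:uD(x)u^{-1}]$ extends to a morphism from $W$ to projective space. Let $\alpha_i\geq0$ be the multiplicity of $E_i$ in the pullback of the hyperplane at infinity. Let $\beta_i\in\Z$ be the order along $E_i$ of the standard algebraic volume form of $\Aff^{2d}\times\cU$.

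By generic smoothness, there is a non-empty open subset of $\Aff^{2d}$ over which $W$ and all intersections of the $E_i$ are smooth. Let $x$ belong to this set. The fibre $W_x$ is a compact complex manifold, and it meets exactly those $E_i$ which dominate $\Aff^{2d}$. In local coordinates on $W_x$ in which $E_i$ is given by $z_i=0$, the density being integrated in $J_\lambda(x)$ is comparable to $\prod_i|z_i|^{2\lambda\alpha_i+2\beta_i}$. Hence $J_\lambda(x)$ is finite if and only if $\lambda\alpha_i+\beta_i>-1$ for each dominant $E_i$. This condition does not depend on $x$.
\end{proof}

\section{Orbital integrals over local fields}\label{sec3}

In this section we turn the analytic condition \eqref{eqn2.2} into an algebraic one, and use it to bound orbital integrals over every completion of $\Q$.

\subsection{Admissible polynomials}
Let $Y$ be the variety of tuples $e=(e_1,\dots,e_d)$ of idempotent matrices of rank one with $e_ie_j=0$ for $i\neq j$. It is the quotient of $\GL_d$ by the diagonal torus. Let $\omega$ be the invariant algebraic volume form on $Y$ which equals $\bigwedge_{i\neq j}dg_{ij}$ at the identity coset. Permuting the $e_i$ changes $\omega$ at most by a sign. We write
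\[ \mu(x,e)=\Big(\sum_ix_{i,1}e_i,\ \dots,\ \sum_ix_{i,k}e_i\Big), \]
which equals $gD(x)g^{-1}$ when $e$ is the coset of $g$. By the Iwasawa decomposition, the invariant measure on $Y(\CC)$ is a multiple of the image of Haar measure on $\mathrm{U}(d)\times\cU$. Since unitary conjugation preserves $\|\cdot\|$, there is a constant $c>0$ such that
\begin{equation}\label{eqn3.1}
J_\lambda(x)=c\int_{Y(\CC)}\big(1+\|\mu(x,e)\|^2\big)^{-\lambda}\,|\omega\wedge\overline{\omega}|.
\end{equation}

Fix $s\in\N$. Let $Z=\Aff^{kd}\times Y^s$, and let $\eta$ be the volume form on $Z$ given by the product of $\bigwedge_{i,l}dx_{i,l}$ and $s$ copies of $\omega$. With $m=kd+skd^2$, define $\pi:Z\to\Aff^m$ by
\[ \pi(x,e^{(1)},\dots,e^{(s)})=\big(x,\mu(x,e^{(1)}),\dots,\mu(x,e^{(s)})\big). \]
On the open set $Z^\circ$ where $\Delta(x)\neq0$, the idempotents can be recovered from $\pi$ by Lagrange interpolation. Thus $\pi$ identifies $Z^\circ$ with a dense open subset of a closed subvariety $X\subset\Aff^m$. We fix a projective resolution of singularities $\widetilde X\to X$, defined over $\Q$, which is an isomorphism over $Z^\circ$. We call a polynomial $P(x)$ \emph{$s$-admissible} if $P\eta$ extends from $Z^\circ$ to a regular form on $\widetilde X$.

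\begin{lemma}\label{lem3.1}
Let $\lambda>0$ and $s\in\N$. There is a finite set $\cP_{\lambda,s}\subset\Z[x]$ of homogeneous $s$-admissible polynomials, of degree at most $s\lambda+2kd$, which have no common zero $x$ with $\nu(x)<\lambda$.
\end{lemma}

\begin{proof}
The $s$-admissible homogeneous polynomials of a given degree form a complex vector space. Since $\widetilde X$ and $\eta$ are defined over $\Q$, this space has a basis in $\Z[x]$. Let $\cP_{\lambda,s}$ be the union of such bases over all degrees up to $s\lambda+2kd$.

Suppose that $\nu(x^0)<\lambda$, and let $P$ be given by Lemma \ref{lem2.2}. By \eqref{eqn2.2} and \eqref{eqn3.1}, the form $P\eta$ is square-integrable on every subset of $Z(\CC)$ on which $\pi$ is bounded. It is therefore locally square-integrable on $\widetilde X(\CC)$. A rational top form with this property has no pole along any divisor, and so it is regular, since $\widetilde X$ is smooth. Thus $P$ lies in the span of $\cP_{\lambda,s}$, and $P(x^0)\neq0$.
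\end{proof}

\subsection{Uniform local estimates}
Let $v$ be a place of $\Q$, and let $A\in\Mat_d(\Q_v)$ have distinct eigenvalues. Put $K_v=\Q_v[A]$, and let $E/\Q_v$ be the splitting field of the characteristic polynomial of $A$. Choose any ordering $e_1,\dots,e_d\in\Mat_d(E)$ of the spectral projectors of $A$. Each $t\in K_v$ is of the form $\sum_i\sigma_i(t)e_i$, and a tuple $\xi\in K_v^k$ has joint spectrum $x(\xi)=(\sigma_i(\xi_l))_{i,l}$. We embed the $\Q_v$-analytic manifold
\[ Y_v=\GL_d(\Q_v)/K_v^\times \]
in $Y(E)$ by sending $g$ to $(ge_ig^{-1})_i$. Then $\mu(x(\xi),g)=g\xi g^{-1}$.

An $E$-valued top form $\phi\,dt_1\wedge\dots\wedge dt_n$ on a $\Q_v$-analytic manifold defines the measure $|\phi|_v\,dt_1\cdots dt_n$. In this way we obtain measures $|\omega|_v$ on $Y_v$ and $|\eta|_v$ on
\[ \cM=K_v^k\times Y_v^s\subset Z(E). \]
The orbital integrals which concern us are
\[ V_v(\xi)=|\omega|_v\big(\{g\in Y_v:|g\xi g^{-1}|_v\leq1\}\big). \]
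They do not depend on the ordering of the $e_i$. We set $R_\infty=2d^d$, and $R_p=1$ for every prime $p$.

\begin{lemma}\label{lem3.2}
Let $P\in\Z[x]$ be $s$-admissible. Then, uniformly in $v$ and $A$, we have
\[ \int_{\{z\in\cM\,:\,|\pi(z)|_v\leq R_v\}}|P\eta|_v\ll_{P,s}1. \]
\end{lemma}

\begin{proof}
In this proof, `bounded' means bounded in terms of $d,k,s$ and $P$. The map $g\mapsto gAg^{-1}$ identifies $Y_v$ with the set of matrices over $\Q_v$ which have the same characteristic polynomial as $A$. Using also linear coordinates on $K_v^k$, we view $\cM$ as the set of $\Q_v$-points of a smooth affine variety, defined by equations of degree at most $d$. Over $E$ this variety is isomorphic to $Z$, by a polynomial map of degree at most $d$. In particular, every proper closed subvariety of $Z$ meets $\cM$ in a null set, so we may restrict to $Z^\circ$.

Embed $\widetilde X$ as a closed subvariety of $\Aff^m\times\PP^r$, compatibly with $\pi$, and cover it by the $r+1$ standard affine charts. Suppose that $|\pi(z)|_v\leq R_v$. By choosing a largest projective coordinate of $z$, we find a chart in which all the affine coordinates of $z$ have absolute value at most $R_v$. Let $n=\dim Z$. On each chart, the regular form $P\eta$ is a finite sum of terms
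\[ G\,df_1\wedge\dots\wedge df_n, \]
where the $f_i$ are affine coordinates and $G$ is a polynomial in the affine coordinates with rational coefficients. These coefficients do not depend on $v$, and so their $v$-adic absolute values are bounded. It therefore suffices to bound the integral of $|df_1\wedge\dots\wedge df_n|_v$ over the part of $\cM$ on which $|f_i|_v\leq R_v$ for all $i$.

If $v=p$, let $(b_j)$ be a $\Z_p$-basis of the ring of integers of $E$. If $v=\infty$, take the basis $1$ or $1,\sqrt{-1}$ of $E$. On $\cM$, write $f_i=\sum_jb_jf_{ij}$, where the $f_{ij}$ take values in $\Q_v$. Then $|b_j|_v\leq1$, and $|f_{ij}|_v\leq R_v$ in the region under consideration. Each $f_i$ is a quotient of polynomials over $E$ of bounded degree in the coordinates of $\cM$. Multiplying above and below by the conjugates of the denominator, we see that the $f_{ij}$ are rational functions over $\Q_v$ of bounded degree. We discard the null set on which a denominator vanishes.

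We now have
\[ |df_1\wedge\dots\wedge df_n|_v\leq\sum_{j_1,\dots,j_n}|df_{1j_1}\wedge\dots\wedge df_{nj_n}|_v, \]
and there are at most $(d!)^n$ terms on the right. By B\'ezout's theorem, each fibre of the map $(f_{1j_1},\dots,f_{nj_n})$ contains a bounded number of points at which the Jacobian is non-zero. By the change of variables formula, the integral of each term is at most a bounded multiple of the measure of $\{t\in\Q_v^n:|t|_v\leq R_v\}$. This measure is bounded.
\end{proof}

To pass from this average to a pointwise bound, we need a mean value inequality.

\begin{lemma}\label{lem3.3}
Let $Q\in\overline{\Q}_v[t_1,\dots,t_n]$ have degree at most $D$, where $D\geq1$. Then, uniformly in $v$, we have
\[ \int_{\{t\in\Q_v^n\,:\,|t|_v\leq1\}}|Q(t)|_v\,dt\gg_{D,n}|Q(0)|_v. \]
\end{lemma}

\begin{proof}
Integrating one variable at a time, we may assume that $n=1$. We may also assume that $Q(0)\neq0$, and write $Q(t)=Q(0)\prod_j(1-t/\alpha_j)$. Put $\delta=1/(8D)$. If $|t|_v\leq1$ and $|1-t/\alpha_j|_v<\delta$, then $|\alpha_j|_v<2$, whence $|t-\alpha_j|_v<2\delta$. For each $j$, the set of such $t\in\Q_v$ has diameter at most $4\delta$, and so has measure at most $4\delta$. Thus $|Q(t)|_v\geq\delta^D|Q(0)|_v$ on a subset of the unit ball of measure at least $1/2$.
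\end{proof}

\begin{prop}\label{prop3.4}
Let $P\in\Z[x]$ be $s$-admissible. Then, uniformly in $v$, $A$ and $\xi\in K_v^k$, we have
\[ V_v(\xi)^s\,|P(x(\xi))|_v\,|\Delta(x(\xi))|_v^{k/2}\ll_{P,s}1 \]
whenever $P(x(\xi))\Delta(x(\xi))\neq0$.
\end{prop}

\begin{proof}
For $t=(t_{l,j})\in\Q_v^{kd}$ with $|t|_v\leq1$, define $\xi(t)\in K_v^k$ by
\[ \xi_l(t)=\xi_l+\sum_{j=0}^{d-1}t_{l,j}\,\xi_1^j\qquad(1\leq l\leq k). \]
If $|g\xi g^{-1}|_v\leq1$, then the entries and the eigenvalues of each matrix $g\xi_l(t)g^{-1}$ have absolute value at most $R_v$. Hence the domain of integration in Lemma \ref{lem3.2} contains every point $(\xi(t),g_1,\dots,g_s)$ such that $|t|_v\leq1$ and $|g_j\xi g_j^{-1}|_v\leq1$ for all $j$. The Jacobian of the affine map $t\mapsto x(\xi(t))$ is, up to sign, the $k$th power of a Vandermonde determinant, and has absolute value $|\Delta(x(\xi))|_v^{k/2}$. Therefore
\[ V_v(\xi)^s\,|\Delta(x(\xi))|_v^{k/2}\int_{|t|_v\leq1}|P(x(\xi(t)))|_v\,dt\ll_{P,s}1. \]
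The result follows from Lemma \ref{lem3.3}.
\end{proof}

\section{Commuting matrices with a given joint spectrum}\label{sec4}

We now prove Theorem \ref{thm1.3}. We may assume that there is a commuting tuple $\bA\in\Mat_d(\Z,N)^k$ with joint spectrum $x$. Since $x$ is simple, there are integers $c_2,\dots,c_k\in[0,d^2]$ such that $A_1+\sum_{l\geq2}c_lA_l$ has distinct eigenvalues. We replace the first matrix of every tuple by this combination. This operation is injective, multiplies $N$ by a bounded factor and does not change $\nu$. We may therefore assume that $\Delta=\Delta(x)$ is non-zero. Note that $\Delta$ is an integer with $|\Delta|\ll N^{d^2}$.

Let $K=\Q[A_1]$. This is a product of number fields, and is the centraliser of $A_1$. Let $\cO$ be its maximal order and $D_K$ its discriminant, so that $D_K\mid\Delta$. We use the notation of \S\ref{sec3} with $A=A_1$.

\begin{lemma}\label{lem4.1}
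For every $\eps>0$, we have
\[ r_N(x)\ll_\eps N^\eps\,V_\infty\Big(\frac{\bA}{2N}\Big)\prod_{p\mid\Delta}V_p(\bA). \]
\end{lemma}

\begin{proof}
We have $A_l=q_l(A_1)$ for some polynomials $q_l$ over $\Q$. Any commuting rational tuple with joint spectrum $x$ satisfies the same relations, and its first matrix has the same squarefree characteristic polynomial as $A_1$. The tuples being counted are therefore $g_j\bA g_j^{-1}$, for $1\leq j\leq r_N(x)$, where the $g_j$ represent distinct cosets in $\GL_d(\Q)/K^\times$.

Let $G$ be the group of adelic points of $\GL_d$, and let $T\subset G$ be the idele group of $K$. For each prime $p$, we normalise Haar measures so that $\GL_d(\Z_p)$ and $\cO_p^\times$ have mass $1$. At $v=\infty$ we use the measures
\begin{equation}\label{eqn4.1}
|\det g|_v^{-d}\,dg\qquad\text{and}\qquad\Big|\bigwedge_id\sigma_i(t)/\sigma_i(t)\Big|_v.
\end{equation}
Let $m_v$ be the resulting quotient measure on $Y_v$.

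Diagonalising over $E$ shows that, at every place, the quotient of the two measures in \eqref{eqn4.1} is $|\omega|_v$. At a prime $p$, the first gives $\GL_d(\Z_p)$ the mass $\prod_{j\leq d}(1-p^{-j})\geq1/4$, and the second gives $\cO_p^\times$ mass at most $|D_K|_p^{1/2}$. Hence
\[ m_\infty=|\omega|_\infty\qquad\text{and}\qquad m_p\leq4|D_K|_p^{1/2}\,|\omega|_p. \]
Let $\Omega_p\subset Y_p$ be the set on which $g\bA g^{-1}$ is integral, and let $\Omega_\infty\subset Y_\infty$ be the set on which $|g\bA g^{-1}|_\infty\leq2N$. If $p\nmid\Delta$, then $\Z_p[A_1]=\cO_p$, and every $A_1$-stable lattice in $\Q_p^d$ is free of rank one over $\cO_p$. In this case $\Omega_p=\GL_d(\Z_p)/\cO_p^\times$, which has $m_p$-measure $1$. Consequently, the set $\Omega=\prod_v\Omega_v\subset G/T$ has measure at most
\begin{equation}\label{eqn4.2}
|D_K|^{-1/2}\,V_\infty\Big(\frac{\bA}{2N}\Big)\prod_{p\mid\Delta}4V_p(\bA).
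\end{equation}

Fix a compact neighbourhood $\cB_\infty$ of $I$ in $\GL_d(\R)$, depending only on $d$. We take it so small that $\cB_\infty^{-1}\cB_\infty\cap\GL_d(\Z)=\{I\}$, and that conjugation by its elements at most doubles $|\cdot|_\infty$. Put $\cB=\cB_\infty\times\prod_p\GL_d(\Z_p)$. Suppose that $bg_j=b'g_{j'}t$, with $b,b'\in\cB$ and $t\in K^\times$. Then $b'^{-1}b$ is rational, so it equals $I$, and it follows that $j=j'$. Thus the image $\cE$ of $\bigcup_j\cB g_j$ in $G/K^\times$ has measure $\gg r_N(x)$. Its projection to $G/T$ lies in $\Omega$. It remains to bound the measure of the fibres of this projection, which we view as subsets of $T/K^\times$.

Write the characteristic polynomial of $A_1$ as a product of monic irreducible polynomials $f_i\in\Z[X]$, and write $K=\prod_iK_i$ accordingly. Let $w_i$ be a rational Pl\"ucker vector of the subspace $\ker f_i(A_1)$. For $g\in G$, put
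\[ H_i(g)=\prod_v|g_vw_i|_v. \]
The subspace $\ker f_i(A_1)$ has dimension one over $K_i$. Hence for $t=(t_i)\in T$ we have $H_i(gt)=H_i(g)\,\mathrm{N}(t_i)$, where $\mathrm{N}$ is the idele norm. Also, $H_i(bg)\asymp H_i(g)$ for $b\in\cB$. Finally, $H_i(g_j)$ is the height of the kernel of $f_i(g_jA_1g_j^{-1})$, which is an integer matrix with entries $O(N^d)$. Thus $1\leq H_i(g_j)\ll N^{d^2}$.

It follows that $1\ll H_i\ll N^{d^2}$ on $\cE$. On any one fibre, each $\log\mathrm{N}(t_i)$ is therefore confined to an interval of length $O(\log2N)$. The group of idele classes of $K_i$ of norm one has measure $O(h_i\mathrm{Reg}_i)$, where $h_i$ and $\mathrm{Reg}_i$ are the class number and regulator. We have the classical bound $h_i\mathrm{Reg}_i\ll_\eps|D_{K_i}|^{1/2+\eps}$; see \cite[Chapter XVI]{La1994}. Each fibre thus has measure
\[ \ll_\eps(\log2N)^d\,|D_K|^{1/2+\eps}. \]
We multiply this by \eqref{eqn4.2}, and use $\prod_{p\mid\Delta}4\ll_\eps|\Delta|^\eps$ and $|D_K|\leq|\Delta|\ll N^{d^2}$. The lemma follows on rescaling $\eps$.
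\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.3}]
Let $s=\lceil2kd^2/\eps\rceil$, and let $\lambda$ be the least multiple of $\eps$ which exceeds $\nu(x)$. Since $\nu(x)\leq d(d-1)/2$, there are $O_\eps(1)$ possible values of $\lambda$. By Lemma \ref{lem3.1}, we may choose $P\in\cP_{\lambda,s}$ with $P(x)\neq0$. This polynomial belongs to a finite set which depends only on $d,k$ and $\eps$.

Evaluate $P$ at each of the $d!$ orderings of $x_1,\dots,x_d$. The values are algebraic integers, and the Galois group of $\overline{\Q}/\Q$ permutes them. Suppose that exactly $n$ of them are non-zero, so that $n\geq1$. Their product $\Pi$ is then a non-zero rational integer.

Write $V_p=V_p(\bA)$ and $V_\infty=V_\infty(\bA/(2N))$. For each place $v$, embed $\overline{\Q}$ in $\overline{\Q}_v$, apply Proposition \ref{prop3.4} to these $n$ orderings, and take the geometric mean. Using the homogeneity of $P$ and $\Delta$ at the real place, we find a constant $C=C(d,k,\eps)\geq1$ such that
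\begin{align*}
V_p^s\,|\Pi|_p^{1/n}\,|\Delta|_p^{k/2}&\leq C,\\
V_\infty^s\,|\Pi|_\infty^{1/n}\,|\Delta|_\infty^{k/2}&\leq C(2N)^{\deg P+kd(d-1)/2}\leq C(2N)^{s\lambda+2kd^2}.
\end{align*}
Let $S$ consist of $\infty$ and the primes dividing $\Delta$. Then $\prod_{v\in S}|\Delta|_v=1$ and $\prod_{v\in S}|\Pi|_v\geq1$. Multiplying our inequalities and taking $s$th roots gives
\[ \prod_{v\in S}V_v\leq C^{|S|}(2N)^{\lambda+\eps}\ll_\eps N^{\nu(x)+3\eps}, \]
where we have used the divisor bound to estimate $C^{|S|}$. Lemma \ref{lem4.1} now completes the proof, since $\eps$ is arbitrary.
\end{proof}

\section{Commuting pairs outside a thin set}\label{sec5}

This section contains the proofs of Theorems \ref{thm1.1} and \ref{thm1.2}, so we take $k=2$. We first show that few generic spectra occur.

\begin{lemma}\label{lem5.1}
There is a non-zero symmetric $F_1\in\Z[x]$ such that the number of $x\in\CC^{2d}$ with $F_1(x)\neq0$ and $r_N(x)>0$ is $O(N^{4\sqrt2\,d^{3/2}})$.
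\end{lemma}

\begin{proof}
Write $x_i=(a_i,b_i)$. Let $q$ be the least positive integer with $(q+1)(q+2)/2\geq d$, and put $n=2q+1$. Then $q(q+1)/2\leq d-1$, whence $n<\sqrt{8d}$. Consider the power sums
\[ p_{r,t}(x)=\sum_{i=1}^da_i^rb_i^t\qquad(r+t\leq n). \]
We claim that some $2d$ of them have a Jacobian determinant which is not identically zero.

Let $x^*$ consist of $d$ distinct points of the set $\{(\alpha,\beta)\in\Z_{\geq0}^2:\alpha+\beta\leq q\}$. If $x_i^*=(\alpha,\beta)$, then the polynomial
\[ \ell(a,b)=\prod_{0\leq j<\alpha}(a-j)\prod_{0\leq j<\beta}(b-j)\prod_{\alpha+\beta<j\leq q}(a+b-j) \]
has degree $q$, is non-zero at $x_i^*$, and vanishes at the other points of the set. Take $f=(a-\alpha)\ell^2$ or $f=(b-\beta)\ell^2$. The differential of $\sum_jf(x_j)$ at $x^*$ is then a non-zero multiple of $da_i$ or $db_i$ respectively. Since $\deg f=n$, the differentials of the $p_{r,t}$ span the cotangent space at $x^*$. This proves the claim.

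Let $F_1$ be the square of such a Jacobian determinant. If $x$ is the joint spectrum of $(A,B)\in\Mat_d(\Z,N)^2$, then $p_{r,t}(x)=\tr(A^rB^t)$ is an integer of size $O(N^n)$. The $2d$ chosen power sums therefore take $O(N^{2dn})$ sets of values. By B\'ezout's theorem, each set of values arises from $O(1)$ points $x$ with $F_1(x)\neq0$.
\end{proof}

We turn to the lower bounds. A thin set can be avoided by a congruence condition.

\begin{lemma}\label{lem5.2}
Let $\Theta\subset\cC_d(\Q)$ be thin. There exist $M\in\N$ and a commuting integer pair $(A_0,B_0)$, where $A_0$ has distinct eigenvalues, such that no integer pair in $\Theta$ is congruent to $(A_0,B_0)$ modulo $M$.
\end{lemma}

\begin{proof}
Cover $\Theta$ by a non-empty finite collection of sets $\Theta_i$, each of one of the two basic types. We use the following standard consequence of the Lang--Weil and Chebotarev theorems; see \cite[\S3.6]{Se2008}. For each $i$, there exist $c_i<1$ and infinitely many primes $\ell$ such that the integral points of $\Theta_i$ occupy at most $c_i\ell^{d^2+d}$ residue classes modulo $\ell$. Now the map
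\begin{equation}\label{eqn5.1}
(A,z_0,\dots,z_{d-1})\longmapsto\Big(A,\sum_{j<d}z_jA^j\Big)
\end{equation}
is injective over $\mathbb{F}_\ell$ on the set where $A$ has non-zero discriminant. This set has $(1+O(1/\ell))\ell^{d^2+d}$ elements. We may therefore choose distinct large primes $\ell_i$, and for each $i$ an element of this set over $\mathbb{F}_{\ell_i}$ whose image is not occupied by $\Theta_i$. Lift these elements to a single integer point by the Chinese remainder theorem. We take $(A_0,B_0)$ to be its image under \eqref{eqn5.1}, and $M=\prod_i\ell_i$.
\end{proof}

\begin{lemma}\label{lem5.3}
Let $A_0,B_0$ and $M$ be as in Lemma \ref{lem5.2}, and let $p\equiv1\pmod M$ be prime. Then there are $\gg p^\kappa$ integer pairs with entries $O(p)$ which are conjugate to $(pA_0,pB_0)$ and congruent to $(A_0,B_0)$ modulo $M$. The implied constants may depend on $A_0,B_0$ and $M$.
\end{lemma}

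\begin{proof}
Let $n=\lfloor d/2\rfloor$ and $\rho=p^{(d-n)/d}$. There are at least $p^{n(d-n)}=p^\kappa$ lattices $L$ with $p\Z^d\subset L\subset\Z^d$ for which $L/p\Z^d$ has dimension $n$. Each has determinant $\rho^d$. There are at most $(\rho/2)^d$ non-zero integer vectors $w$ with $|w|_\infty\leq\rho/6$. Each of them is non-zero modulo $p$, and so belongs to a proportion $(p^n-1)/(p^d-1)\leq\rho^{-d}$ of our lattices. Hence at least half of the lattices contain no such vector.

By Minkowski's second theorem, each of these lattices has the form $g\Z^d$, where $\|g\|\ll\rho$ and $\det g=p^{d-n}$. Now $\det g\equiv1\pmod M$, and $\SL_d(\Z)$ surjects onto $\SL_d(\Z/M\Z)$. Multiplying on the right by one of finitely many elements of $\SL_d(\Z)$, we may therefore assume that $g\equiv I\pmod M$. Fix one such $g$ for each lattice. Cramer's rule gives $\|g^{-1}\|\ll\rho^{-1}$, and the matrix $pg^{-1}$ is integral and congruent to $I$ modulo $M$. Thus
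\[ (pg^{-1}A_0g,\ pg^{-1}B_0g) \]
is a pair of the required kind.

It remains to show that each pair arises $O(1)$ times. If $g$ and $g'$ give the same pair, then $t=g'g^{-1}$ lies in the centraliser $K=\Q[A_0]$. The matrices $pt$ and $pt^{-1}$ are integral, so they lie in the maximal order $\cO$ of $K$. The ideal $pt\cO$ therefore divides $p^2\cO$, which leaves at most $3^d$ possibilities for it. Since $\|t\|,\|t^{-1}\|\ll1$, the ratio of two values of $t$ which give the same ideal is an element of $\cO$ with bounded entries. There are $O(1)$ such elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.2}]
The upper bound follows from Theorem \ref{thm1.3} and Proposition \ref{prop2.4}. For the lower bound, recall that every symmetric polynomial in $\Q[x]$ is a polynomial in the power sums $p_{r,t}(x)=\tr(A^rB^t)$. Hence a non-zero symmetric $F$ cuts out a proper closed subvariety of $\cC_d$, defined over $\Q$. Apply Lemma \ref{lem5.2} to its rational points. Then apply Lemma \ref{lem5.3} with a prime $p\equiv1\pmod M$ in $[cN,2cN]$, where $c>0$ is sufficiently small. This gives $\gg N^\kappa$ pairs in $\Mat_d(\Z,N)^2$ with the same joint spectrum $x$, and $F(x)\neq0$.
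\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.1}]
Let $F$ and $F_1$ be as in Proposition \ref{prop2.4} and Lemma \ref{lem5.1}, and let $\cZ$ be the proper closed subvariety of $\cC_d$ cut out by $FF_1$. Then
\[ \mathfrak{C}_d(N;\cZ)\leq\sum_{F(x)F_1(x)\neq0}r_N(x)\ll_\eps N^{4\sqrt2\,d^{3/2}+\kappa+\eps}. \]
Since $4\sqrt2<6$, this proves \eqref{eqn1.2}.

Now let $\Theta$ be thin, take $A_0,B_0$ and $M$ from Lemma \ref{lem5.2}, and let $c>0$ be sufficiently small. For large $N$, there are $\gg N/\log N$ primes $p\equiv1\pmod M$ in $[cN,2cN]$. For each of them, Lemma \ref{lem5.3} provides $\gg N^\kappa$ pairs $(A,B)$ with entries in $[-N/2,N/2]$. If $y,z\in[-N/2,N/2]$ are multiples of $M$, then $(A+yI,B+zI)$ is a commuting pair in $\Mat_d(\Z,N)^2\setminus\Theta$.

These pairs are all distinct. Indeed, the discriminant of $A+yI$ is $p^{d(d-1)}$ times that of $A_0$, which determines $p$, and the two traces then determine $y$ and $z$. We obtain $\gg N^{\kappa+3}/\log N$ pairs, which proves \eqref{eqn1.3}.
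\end{proof}

\section{Supplementary results and further remarks}\label{sec6}

\subsection{Commuting tuples}
Theorem \ref{thm1.1} extends to the principal component of the variety of commuting $k$-tuples, for every $k\geq2$. This is the closure of the set of tuples in which $A_1$ has distinct eigenvalues. If $(A_1,A_2)\notin\cZ$, then each of $A_3,\dots,A_k$ lies in the $d$-dimensional space $\Q[A_1]$, and so can be chosen in $O(N^d)$ ways. This gives the upper bound
\[ O(N^{d^2/4+6d^{3/2}+(k-2)d}) \]
on a dense open subset. In the other direction, Lemmas \ref{lem5.2} and \ref{lem5.3} hold with the same proofs, once \eqref{eqn5.1} is given $k-1$ polynomials in $A$. They yield $\gg N^{\kappa+k+1}/\log N$ tuples outside any thin set. The leading term $d^2/4$ in the exponent is therefore the same for every fixed $k\geq2$.

\subsection{Further remarks}
We leave two questions open. First, we have not described $\cZ$ explicitly, because the polynomial in Proposition \ref{prop2.4} comes from a resolution of singularities. It would be interesting to know exactly which configurations of $d$ points in the plane satisfy $\nu(x)\leq\kappa$.

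Second, Theorem \ref{thm1.1} does not determine the lower order terms in the exponent. The term $6d^{3/2}$ arises from applying the worst-case bound of Theorem \ref{thm1.2} to every spectrum, whereas our lower bound uses only the translates and dilates of one spectrum. It seems plausible that the true exponent is $\lfloor d^2/4\rfloor+3$ for all large $d$. To prove this by our method, one would need a form of Theorem \ref{thm1.2} which saves a large power of the height of $x$, measured modulo translations and dilations.

\end{document}
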